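\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\btau}{\bar\tau}
\newcommand{\bU}{\bar U}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\negl}{O(T^{-\infty})}

\title{Sharp mixing rates for time changes \\ of Teichm\"uller flows and homogeneous flows}
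\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every bounded H\"older time change of the Teichm\"uller flow is rapid mixing, for every ergodic $\SL_2(\R)$-invariant probability measure. For time changes that slow the flow down in the cusp, we determine the optimal polynomial rate. The results hold for general Lie group actions with a spectral gap, including diagonal flows on noncompact homogeneous spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that $\phi_T$ is a flow preserving a probability measure $\nu$. The correlations of two bounded observables $v,w$ are
\[
\rho_{v,w}(T)=\int v\;w\circ\phi_T\,d\nu-\int v\,d\nu\int w\,d\nu .
\]
A {\em time change} traverses the same orbits at a different speed. This has no effect on ergodicity, but it can alter the decay of $\rho_{v,w}$ or destroy mixing altogether. It is natural to ask which flows continue to mix quickly whatever regular speed is chosen.

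Much is known for Anosov flows. Dolgopyat~\cite{D98a,D98b} proved that joint nonintegrability of the strong foliations gives {\em rapid mixing}, meaning decay faster than any given power for observables of sufficient regularity. Tsujii \& Zhang~\cite{TZ} obtained exponential decay for all mixing $C^\infty$ Anosov flows in dimension three.

Beyond the Anosov case, two basic families of exponentially mixing flows are the partially hyperbolic flows on semisimple homogeneous spaces~\cite{KM96} and the Teichm\"uller flows~\cite{AGY,AG}. Both are one-parameter subgroups of a Lie group action with a spectral gap, and this structure is lost after a time change. Dong~\cite{Dong} proved the K-property for smooth time changes of accessible homogeneous flows on compact quotients. Very recently, Dong \& Qiao~\cite{DQ} proved exponential mixing for $C^\infty$ time changes on compact irreducible semisimple quotients. These papers leave open the cases of H\"older speeds, of noncompact quotients, and of the Teichm\"uller flow. For general time changes of the latter, we know of no previous rate of mixing.

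On a noncompact space, it is also natural to let the speed tend to zero in the cusp, and then only polynomial decay can be expected. For flows modelled by a Young tower, a roof function with tails $O(r^{-\beta})$ leads to the rate $O(T^{-(\beta-1)})$ by work of Melbourne~\cite{M09,M18} and B\'alint, Butterley \& Melbourne~\cite{BBM}. There it is assumed that approximate eigenfunctions do not exist, and that one observable is smooth along the flow.

Here we treat these problems together, for Lie group actions with a spectral gap. Let $1/\tau$ be the speed and let $\mu$ be the invariant measure of the action. Subject to the hypotheses in Section~\ref{sec:setup}, we prove the following.
\begin{itemize}
\item If $\tau$ is bounded and H\"older, then the time change is rapid mixing (Corollary~\ref{cor:rapid}).
\item If $\mu(\tau>r)=O(r^{-\beta})$ with $\beta>1$, then $\rho_{v,w}(T)=O(T^{-(\beta-1)})$ (Theorem~\ref{thm:holder}). Conversely, this rate forces the tail bound (Proposition~\ref{prop:lower}).
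\item For $C^2$ time changes of diagonal flows of semisimple groups, these rates hold for all H\"older observables, with no extra smoothness along the flow (Theorem~\ref{thm:smooth}).
\end{itemize}
No genericity or nonintegrability condition is imposed on $\tau$. For example, the Teichm\"uller flow run at a smooth speed comparable to $(\text{systole})^{2/\beta}$ has optimal mixing rate $T^{-(\beta-1)}$; see Theorem~\ref{thm:teich}.

\begin{rmk}
(a) For $C^\infty$ speeds on compact irreducible quotients, the exponential bound in~\cite{DQ} is stronger than ours, and it does not need assumption~\eqref{eq:gen} below. We do not prove exponential decay for any time change.

(b) Several ingredients come from earlier work. Ruling out approximate eigenfunctions by continuity of a temporal distance is an idea of Dolgopyat~\cite{D98a,D98b}. Our cycle functionals are those of Katok \& Kononenko~\cite{KK}, which were applied to time changes in~\cite{Dong}. Twisted stable and unstable translations, their averages, and the use of cycles to constrain almost invariant vectors appear in~\cite{DQ} and in earlier work cited there. Truncating at a level that depends on $T$, with estimates uniform in the level, follows~\cite{M09,BBM}.
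\end{rmk}

Part~I contains the general theory. No Markov structure is used. Frequencies away from zero are handled by a contraction in $L^2$, and frequencies near zero by a repeated coupling along stable leaves. Part~II contains the applications and the lower bounds.

\paragraph{Notation}
Both $A\ll B$ and $A=O(B)$ mean that $|A|\le CB$. The constants $C,c>0$ may vary from line to line. They never depend on the time $T$, the frequency $b$, the truncation level $N$ or the observables. A quantity is $\negl$ if it is $O(T^{-q})$ for every $q$. The norm on $L^p(\mu)$ is $|\;|_p$.

\part{Mixing rates for time changes of group actions}

\section{Actions with a spectral gap and their time changes}
\label{sec:setup}

This section introduces the setting and the main theorems.

Let $G$ be a connected Lie group of dimension $d\ge1$ with Lie algebra $\fg$. Fix a right-invariant Riemannian metric and let $|g|$ be the distance from $g$ to the identity. When $g$ is specified to lie in a Lie subgroup, the distance is measured inside that subgroup. Suppose that $G$ acts measurably on a standard probability space $(X,\mu)$, preserving $\mu$, with a {\em spectral gap}:
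\begin{equation}\label{eq:gap}
\Big|f-\int f\,d\mu\Big|_2\ll\sup_{|g|\le1}|f\circ g-f|_2\quad\text{for all $f\in L^2(\mu)$.}
\end{equation}

Fix $Y\in\fg$ and set $a_t=\exp(tY)$. Write $\fg=\fg^s\oplus\fg^c\oplus\fg^u$, according to whether the eigenvalues of $\ad Y$ have negative, zero or positive real part. We assume that
\begin{equation}\label{eq:gen}
\text{$\fg^s$ and $\fg^u$ generate the Lie algebra $\fg$.}
\end{equation}
Let $G^s$, $G^u$, $G^{cs}$ be the connected subgroups with Lie algebras $\fg^s$, $\fg^u$, $\fg^c\oplus\fg^s$. The first two are nilpotent, hence unimodular; their closed unit balls are denoted $B^s$, $B^u$. Choose $\lambda>0$ smaller than the modulus of every nonzero real part of an eigenvalue of $\ad Y$, and let $\Lambda=\|\ad Y\|$. Writing $g^{(t)}=a_tga_{-t}$, we have
\begin{equation}\label{eq:rates}
|n^{(t)}|\ll e^{-\lambda t}|n|,\quad |u^{(-t)}|\ll e^{-\lambda t}|u|,\quad
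|p^{(t)}|\ll(1+t)^d|p|,\quad |g^{(\pm t)}|\le e^{\Lambda t}|g|,
\end{equation}
for $t\ge0$, $n\in G^s$, $u\in G^u$, $p\in G^{cs}$, $g\in G$.

\paragraph{Time changes}
Let $\tau:X\to[1,\infty)$ be integrable with mean $\btau$. (Any positive lower bound can be normalised to $1$.) Put $\tau_t(x)=\int_0^t\tau(a_rx)\,dr$. The time change is the flow $\phi$ defined by
\[
\phi_{\tau_t(x)}x=a_tx .
\]
It preserves $\nu=\btau^{-1}\tau\mu$. We always assume that for some $\alpha\in(0,1]$ and $C_1\ge1$:
\begin{itemize}
\item[(H1)] $|\log\tau(gx)-\log\tau(x)|\le C_1|g|^\alpha$ for all $x\in X$, $|g|\le1$.
\end{itemize}
Thus $\tau(gx)\ll\tau(x)$ and $|\tau(gx)-\tau(x)|\ll\tau(x)|g|^\alpha$ for $g$ in a bounded set. Each of our two theorems uses one of the following further conditions.
\begin{itemize}
\item[(H2)] There is $\kappa\in[0,\alpha\lambda)$ with $\tau(a_tx)\le C_1e^{\kappa|t|}\tau(x)$ for all $x\in X$, $t\in\R$.
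\item[(H3)] The maps $g\mapsto\tau(gx)$ are $C^2$, and the Lie derivatives satisfy $|E\tau|\le C_1\tau$ and $|EE'\tau|\le C_1\tau$ for all unit vectors $E,E'\in\fg$.
\end{itemize}
Note that (H3) implies (H1) with $\alpha=1$. The tail condition, for given $\beta>1$, is
\begin{equation}\label{eq:tail}
\mu(\tau>r)\le C_2r^{-\beta}\quad\text{for all $r>0$.}
\end{equation}

\paragraph{Observables}
Fix $\eta\in(0,\alpha]$. Let $C^\eta$ be the space of measurable $v:X\to\R$ for which
\[
\|v\|_\eta=\sup_x|v(x)|+\sup_{x,\,g\neq e}|g|^{-\eta}|v(gx)-v(x)|
\]
is finite. Only regularity along $G$-orbits is involved. Let $C^{\eta,m}$ consist of those $w\in C^\eta$ such that the functions $s\mapsto w(\phi_sx)$ are $C^m$ with uniformly bounded derivatives. The norm $\|w\|_{\eta,m}$ is $\|w\|_\eta$ plus the suprema of these derivatives.

\begin{thm}\label{thm:holder}
Assume (H1), (H2) and~\eqref{eq:tail}. Then there are $m\ge1$ and $C>0$ with
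\[
|\rho_{v,w}(T)|\le C\|v\|_\eta\|w\|_{\eta,m}\,T^{-(\beta-1)}
\quad\text{for all $v\in C^\eta$, $w\in C^{\eta,m}$, $T\ge1$.}
\]
\end{thm}

\begin{thm}\label{thm:smooth}
Let $G$ be semisimple and let $\ad Y$ be diagonalisable over $\R$. Assume (H3) and~\eqref{eq:tail}. Then there is $C>0$ with
\[
|\rho_{v,w}(T)|\le C\|v\|_\eta\|w\|_\eta\,T^{-(\beta-1)}
\quad\text{for all $v,w\in C^\eta$, $T\ge1$.}
\]
\end{thm}

A function $\tau\ge1$ in $C^\alpha$ is bounded, so it satisfies (H1), (H2) with $\kappa=0$, and~\eqref{eq:tail} for every $\beta$. Hence:

\begin{cor}\label{cor:rapid}
If $\tau\in C^\alpha$, then $\phi$ is rapid mixing: for every $q>0$ there is $m\ge1$ such that $\rho_{v,w}(T)=O(\|v\|_\eta\|w\|_{\eta,m}T^{-q})$. \qed
\end{cor}

\begin{rmk}\label{rmk:moll}
The spaces $C^{\eta,m}$ are large. Let $w_0\in C^\eta$ and let $\omega_0$ be a smooth probability density supported in $(0,1)$. Then
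\[
w(x)=\int w_0(\phi_sx)\omega_0(s)\,ds=\int_0^1(w_0\tau)(a_tx)\,\omega_0(\tau_t(x))\,dt
\]
lies in $C^{\eta,m}$ for all $m$. Indeed, the first formula gives smoothness along $\phi$. In the second, for $|g|\le1$, the integrands at $x$ and $gx$ vanish unless $t\ll1/\tau(x)$, and for such $t$ they differ by $O(\tau(x)|g|^\eta)$.
\end{rmk}

\paragraph{Truncations}
Fix a smooth nondecreasing concave function $\Psi:[0,\infty)\to[0,1]$ that equals the identity on $[0,\frac12]$ and is constant on $[1,\infty)$. For $N\ge2$, the {\em truncation at level $N$} is $\tilde\tau=N\Psi(\tau/N)$. Then $1\le\tilde\tau\le\min\{\tau,N\}$, and $\tilde\tau=\tau$ where $\tau\le N/2$. Since $y\Psi'(y)\le\Psi(y)$ and $y^2|\Psi''(y)|\ll\Psi(y)$, each of (H1)--(H3) and~\eqref{eq:tail} passes from $\tau$ to $\tilde\tau$ with constants independent of $N$.

\section{Absence of approximate eigenfunctions}
\label{sec:approx}

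Throughout this section and the next, $\tau$ satisfies the hypotheses of one of the two theorems, and in addition $\tau\le N$. We show here that no function is almost invariant under the flow and the stable and unstable translations, once these are twisted by $\tau$.

\subsection{Twisted translations}

For $n\in G^s$ and $u\in G^u$, define
\[
\sigma_n(x)=\int_0^\infty\{\tau(a_tx)-\tau(a_tnx)\}\,dt,\qquad
\sigma_u(x)=-\int_{-\infty}^0\{\tau(a_tx)-\tau(a_tux)\}\,dt .
\]
The integrals converge uniformly by (H1) and~\eqref{eq:rates}. For $g,g'$ both in $G^s$ or both in $G^u$, the definitions and invariance of $\mu$ give
\begin{gather}
\sigma_{gg'}(x)=\sigma_g(g'x)+\sigma_{g'}(x),\qquad \int\sigma_g\,d\mu=0,\label{eq:cocycle}\\
\sigma_g(x)=\tau_t(x)-\tau_t(gx)+\sigma_{g^{(t)}}(a_tx)\quad\text{for all $t\in\R$.}\label{eq:equiv}
\end{gather}

\begin{prop}\label{prop:hol}
There is $\gamma\in(0,\eta]$ such that, for $g$ in a bounded subset of $G$ and $n,n'$ in a bounded subset of $G^s$ (or of $G^u$),
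\[
|\sigma_{n'}(gx)-\sigma_n(x)|\ll N(|g|+|n'n^{-1}|)^\gamma .
\]
If (H2) holds, then $N$ may be replaced by $\tau(x)$.
\end{prop}

\begin{proof}
We treat $G^s$. Take $\hat\tau=N$ and $\kappa=0$ for the first statement, and $\hat\tau=\tau(x)$ for the second. In both cases $\tau(a_tgx)\ll e^{\kappa t}\hat\tau$ for $t\ge0$ and bounded $g$. Let $f_t(x)=\tau(a_tx)-\tau(a_tnx)$. By (H1) and~\eqref{eq:rates},
\[
|f_t(x)|+|f_t(gx)|\ll\hat\tau e^{-(\alpha\lambda-\kappa)t}|n|^\alpha,\qquad
|f_t(gx)-f_t(x)|\ll\hat\tau e^{(\kappa+\alpha\Lambda)t}|g|^\alpha .
\]
(When $e^{\Lambda t}|g|>1$, the second bound follows from the first.) A geometric mean with small weight on the second bound gives $|f_t(gx)-f_t(x)|\ll\hat\tau e^{-ct}|g|^\gamma$. Integrating, $|\sigma_n(gx)-\sigma_n(x)|\ll\hat\tau|g|^\gamma$ and $|\sigma_n(gx)|\ll\hat\tau|n|^\alpha$. To change $n$ to $n'$, use $\sigma_{n'}-\sigma_n=\sigma_{n'n^{-1}}\circ n$.
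\end{proof}

Fix this $\gamma$. Note also that $|\tau(gx)-\tau(x)|\ll N|g|^\gamma$ for all $g\in G$.

For $b\in\R$, define unitary operators on complex $L^2(\mu)$ by
\[
U^tf=e^{ib\tau_t}f\circ a_t,\qquad \pi(g)f=e^{ib\sigma_g}f\circ g\quad\text{for $g\in G^s\cup G^u$.}
\]
The dependence on $b$ is suppressed. The $U^t$ form a one-parameter group, and by~\eqref{eq:cocycle} and~\eqref{eq:equiv},
\begin{equation}\label{eq:comm}
\pi(g')\pi(g)=\pi(gg'),\qquad \pi(g)U^t=U^t\pi(g^{(t)}),
\end{equation}
for $g,g'$ in the same subgroup. We measure the failure of invariance by
\[
\cD_b(f)=\sup_{g\in B^s\cup B^u}|\pi(g)f-f|_2+\sup_{|t|\le1}|U^tf-f|_2 .
\]

\begin{lemma}\label{lem:gap}
Under the hypotheses of Theorem~\ref{thm:holder}, there are $\xi>0$ and $c\in(0,1)$ such that
\begin{equation}\label{eq:delta}
\cD_b(f)\ge\delta(b)|f|_2,\qquad\text{where }\;\delta(b)=c\min\{|b|,|b|^{-\xi}\},
\end{equation}
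for all $b\neq0$ and $f\in L^2(\mu)$. Under the hypotheses of Theorem~\ref{thm:smooth}, this holds for every $\xi>0$, with $c$ depending on $\xi$.
\end{lemma}

The proof occupies the rest of this section.

\subsection{Cycles}

The span of the vectors $\Ad(g)E$, where $E\in\fg^s\cup\fg^u$ and $g$ is a finite product of elements of $G^s\cup G^u$, is invariant under $\ad\fg^s$ and $\ad\fg^u$. By~\eqref{eq:gen} it equals $\fg$. Choose a basis $\Ad(g_i)E_i$, $1\le i\le d$, of such vectors, and fix an expression for each $g_i$ as a product. Then
\begin{equation}\label{eq:word}
(t_1,\dots,t_d)\mapsto\prod_{i=1}^dg_i\exp(t_iE_i)g_i^{-1}
\end{equation}
is a local diffeomorphism at $0$. Hence each $g$ with $|g|\le1$ is a product of boundedly many elements of $B^s\cup B^u$, and~\eqref{eq:gap} gives
\begin{equation}\label{eq:sugap}
\Big|f-\int f\,d\mu\Big|_2\ll\sup_{g\in B^s\cup B^u}|f\circ g-f|_2 .
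\end{equation}

A {\em cycle of height $\theta\in[0,1]$} is a sequence $n_1,\dots,n_\ell\in G^s\cup G^u$ with $n_\ell\cdots n_1=a_\theta$. Its {\em functional} is
\[
\Delta(x)=\tau_\theta(x)-\sum_{i=1}^\ell\sigma_{n_i}(n_{i-1}\cdots n_1x).
\]

\begin{prop}\label{prop:cycle}
(a) $\int\Delta\,d\mu=\theta\btau\ge\theta$.

(b) For cycles with $\ell$ and $\max|n_i|$ bounded, $|e^{ib\Delta}-1|_2\ll\cD_b(f)$ whenever $|f|_2=1$.
\end{prop}

\begin{proof}
Part (a) follows from~\eqref{eq:cocycle}. For (b), put $D=\cD_b(f)$. We have
\[
\pi(n_1)\cdots\pi(n_\ell)f=e^{-ib\Delta}U^\theta f .
\]
The left-hand side and $U^\theta f$ are both within $O(D)$ of $f$, so $|(e^{ib\Delta}-1)f|_2\ll D$. Moreover, $\big||f|\circ g-|f|\big|\le|\pi(g)f-f|$ pointwise. By~\eqref{eq:sugap}, $|f|$ is within $O(D)$ of a nonnegative constant in $L^2$. Since $|f|_2=1$, it follows that $\big||f|-1\big|_2\ll D$. These two estimates give (b).
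\end{proof}

Part (a) is the reason that no nonintegrability hypothesis is needed.

\subsection{H\"older time changes}

\begin{proof}[Proof of Lemma~\ref{lem:gap}, first statement]
Inverting~\eqref{eq:word} yields cycles of height $\theta\in[0,\theta_0]$, for some $\theta_0>0$, whose entries depend smoothly on $\theta$. Let $\Delta_\theta$ be their functionals. At $\theta=0$ the word cancels letter by letter, so $\Delta_0=0$ by~\eqref{eq:cocycle}. By Proposition~\ref{prop:hol}, there is a constant $C_3$ such that
\[
|\Delta_\theta-\Delta_{\theta'}|\le C_3\tau|\theta-\theta'|^\gamma .
\]
In particular $|\Delta_{\theta_0}|\le C_3\tau$. Using~\eqref{eq:tail}, fix $r$ with $C_3\int\tau1_{\{\tau>r\}}\,d\mu\le\theta_0/2$.

Let $|f|_2=1$ and $D=\cD_b(f)$. Set $k=\lceil(C_3r|b|)^{1/\gamma}\rceil$ and $y_j=b\Delta_{j\theta_0/k}$ for $0\le j\le k$. Let $B$ be the set where $|e^{iy_j}-1|>1$ for some $j$. By Proposition~\ref{prop:cycle}(b) and Chebyshev's inequality, $\mu(B)\ll kD^2$.

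On $\{\tau\le r\}\setminus B$, every $y_j$ lies in $2\pi\Z+[-\frac\pi3,\frac\pi3]$, while $y_0=0$ and $|y_{j+1}-y_j|\le1$. By induction $|y_k|\le\frac\pi3$, and so $|y_k|\le2|e^{iy_k}-1|$ on this set. Integrating separately over this set, over $\{\tau\le r\}\cap B$ and over $\{\tau>r\}$,
\[
\theta_0\le\int\Delta_{\theta_0}\,d\mu\le C|b|^{-1}D+CrkD^2+\theta_0/2 .
\]
Hence $D\gg\min\{|b|,k^{-1/2}\}$, which gives~\eqref{eq:delta} with $\xi=1/(2\gamma)$.
\end{proof}

\subsection{Twice differentiable time changes}

\begin{prop}\label{prop:small}
Assume the hypotheses of Theorem~\ref{thm:smooth} and fix $p\in(1,\beta)$. For all small $\theta>0$ there is a cycle of height $\theta$, with $\ell$ and $\max|n_i|$ bounded, whose functional satisfies $|\Delta|_p\ll\theta\log(1/\theta)$.
\end{prop}

\begin{proof}
Choose a maximal $\R$-split abelian subalgebra $\mathfrak a$ containing $Y$. The restricted roots that are positive on $Y$ have no common kernel in $\mathfrak a$, since an element of this kernel commutes with $\fg^s$ and $\fg^u$ and so is central. Hence $Y=\sum c_iY_i$, where the $Y_i\in\mathfrak a$ are coroots of such roots.

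Fix $i$. There is an $\mathfrak{sl}_2$-triple with $[E,F]=Y_i$, $[Y,E]=lE$, $[Y,F]=-lF$ and $l>0$. Write $u(r)=\exp(rE)$, $n(r)=\exp(rF)$ and $q=1+r^2$. Multiplication of $2\times2$ matrices shows that for small $r>0$,
\[
u(-rq)\,n(-r/q)\,u(r)\,n(r)=\exp((\log q)Y_i).
\]
Let $x=x_0,x_1,\dots,x_4$ be the successive images of $x$ under these four letters, and put $y_j=a_tx_j$. The sum of the four terms $\sigma$ along this path is
\[
\Sigma=\int_0^\infty\{\tau(y_0)-\tau(y_1)+\tau(y_2)-\tau(y_3)\}\,dt
-\int_{-\infty}^0\{\tau(y_1)-\tau(y_2)+\tau(y_3)-\tau(y_4)\}\,dt .
\]
Let $I_t$ denote the first integrand. We have
\[
y_1=n(re^{-lt})y_0,\qquad y_2=u(re^{lt})y_1,\qquad y_3=n(-re^{-lt}/q)y_2 .
\]
Since $|\tau|_p\ll1$ and each $y_j$ has distribution $\mu$, condition (H3) gives $|I_t|_p\ll re^{-lt}$ for all $t\ge0$. If $re^{lt}\le1$, then $y_2=gy_0$ with $|g|\ll re^{lt}$, and Taylor's formula gives
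\[
I_t=re^{-lt}\{q^{-1}F\tau(y_2)-F\tau(y_0)\}+O(r^2\tau(y_0))=O(r^2\tau(y_0)).
\]
Therefore $\int_0^\infty|I_t|_p\,dt\ll r^2\log(1/r)$. The second integral is estimated in the same way, comparing $E\tau$ at $y_1$ and $y_3$. Thus $|\Sigma|_p\ll r^2\log(1/r)$.

Choose $r$ so that $\log q=|c_i|\theta$, and use the inverse word if $c_i<0$. As the $Y_i$ commute, concatenating the words with $c_i\neq0$ gives a cycle of height $\theta$. Finally, $|\tau_\theta|_p\ll\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}, second statement]
Let $|f|_2=1$. Take the cycle in Proposition~\ref{prop:small} with $\theta=\theta_1(1+|b|)^{-1-\xi}$, where $\theta_1>0$ is small. For real $y$ we have $|y|\le2|e^{iy}-1|+|y|^p$. Applying this to $b\Delta$ and using Proposition~\ref{prop:cycle},
\[
|b|\theta\le C\cD_b(f)+C(|b|\theta)^p\log^p(1/\theta).
\]
Now $|b|\theta\le\theta^{\xi/(1+\xi)}$ and $\theta\le\theta_1$. So for $\theta_1$ small enough, the last term is at most $|b|\theta/2$ for all $b$. Hence $\cD_b(f)\gg|b|\theta$, which gives~\eqref{eq:delta}.
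\end{proof}

\section{Decay estimates for the twisted operators}
\label{sec:decay}

We now turn Lemma~\ref{lem:gap} into a contraction. For $f\in L^2(\mu)$, let
\[
[f]=|f|_2+\sup_{g\neq e}|g|^{-\gamma}|f\circ g-f|_2 .
\]
Fix a smooth, compactly supported probability density $\psi$ on $G^u$ that is invariant under inversion and positive on $\{|u|\le2\}$. For $L\ge3$, define the contractions
\[
R=\int_{G^u}\pi(u)\psi(u)\,du,\qquad \bU=\frac14\int_{L-2}^{L+2}U^t\,dt .
\]

\begin{prop}\label{prop:R}
For $f,V\in L^2(\mu)$ and $t\ge0$:
\begin{itemize}
\item[(a)] $\sup_{g\in B^u}|\pi(g)f-f|_2^2\ll|f|_2^2-|Rf|_2^2$ and $\sup_{|\theta|\le1}|U^\theta f-f|_2^2\ll|f|_2^2-|\bU f|_2^2$.
\item[(b)] $|RU^tRf-RU^tf|_2\ll e^{-\lambda t}|f|_2$.
\item[(c)] $|\int V\,U^t(f-Rf)\,d\mu|\ll(1+|b|N)e^{-\gamma\lambda t}[V]\,|f|_2$.
\end{itemize}
\end{prop}

\begin{proof}
(a) By unitarity, $|f|_2^2-|Rf|_2^2=\int|\pi(u)f-Rf|_2^2\,\psi(u)\,du$. Also
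\[
|\pi(g)f-f|_2=|\pi(gu)f-\pi(u)f|_2\le|\pi(gu)f-Rf|_2+|\pi(u)f-Rf|_2 .
\]
Square and average over $u\in B^u$. The same argument for the group $\R$, applied to $U^Lf$, gives the second estimate.

(b) By~\eqref{eq:comm}, $U^t\pi(u)=\pi(g)U^t$ with $g=u^{(-t)}$, and $|g|\ll e^{-\lambda t}$ for $u\in\supp\psi$. Since $R\pi(g)=\int\pi(u)\psi(g^{-1}u)\,du$, we have $\|R\pi(g)-R\|\ll|g|$.

(c) Use the same identity, and transfer $\pi(g)$ to $V$. By Proposition~\ref{prop:hol},
\[
|(e^{ib\sigma_g}V)\circ g^{-1}-V|_2\ll(1+|b|N)|g|^\gamma[V]. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:reg}
For $W\in L^2(\mu)$, $t\ge0$ and $n\in G^s$,
\[
|\pi(n)RU^tW-RU^tW|_2\ll(1+|b|N)(1+t)^{d+1}[W]\,|n|^\gamma .
\]
\end{prop}

\begin{proof}
We may assume that $|n|$ is small. Multiplication $G^{cs}\times G^u\to G$ is a local diffeomorphism at the identity. Applying its inverse to $unu^{-1}$, for $u$ near $\supp\psi$, we can write
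\[
un=pu',\qquad p\in G^{cs},\quad u'\in G^u,\quad |p|+|u'u^{-1}|\ll|n| .
\]
Here $u'$ is a smooth function of $(u,n)$ that equals $u$ when $n=e$. So $u\mapsto u'$ carries $\psi$ to a density within $O(|n|)$ of $\psi$ in $L^1$. It therefore suffices to compare, for fixed $u$, the functions
\begin{align*}
\pi(n)\pi(u)U^tW(x)&=e^{ib\{\sigma_n(x)+\sigma_u(nx)+\tau_t(pu'x)\}}\,W(p^{(t)}a_tu'x),\\
\pi(u')U^tW(x)&=e^{ib\{\sigma_{u'}(x)+\tau_t(u'x)\}}\,W(a_tu'x).
\end{align*}
By Proposition~\ref{prop:hol}, $|\sigma_n(x)|+|\sigma_u(nx)-\sigma_{u'}(x)|\ll N|n|^\gamma$. By~\eqref{eq:rates},
\[
|\tau_t\circ p-\tau_t|\ll N(1+t)^{d+1}|n|^\gamma,\qquad
|W\circ p^{(t)}-W|_2\ll(1+t)^d[W]\,|n|^\gamma .
\]
Adding these errors completes the proof.
\end{proof}

\begin{lemma}\label{lem:contract}
For $b\neq0$, $k\ge1$ and $L\ge3$,
\[
|R\bU^kW|_2\ll\big\{e^{-c\delta(b)^2k}+k(1+|b|N)(kL)^{d+1}e^{-\gamma\lambda L}\big\}[W].
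\]
\end{lemma}

\begin{proof}
Let $\cE=(1+|b|N)(kL)^{d+1}e^{-\gamma\lambda L}[W]$ and $f_j=R\bU^jW$. Fix $j<k$ and put $f=\bU f_j$. By Proposition~\ref{prop:R}(b), $|f_{j+1}-Rf|_2\ll\cE$.

We estimate $\cD_b(f)$. The function $f_j$ is an average of functions $RU^tW$ with $0\le t\le2kL$. So for $n\in B^s$, by~\eqref{eq:comm} and Proposition~\ref{prop:reg},
\[
|\pi(n)f-f|_2\le\sup_{t\ge L-2}|\pi(n^{(t)})f_j-f_j|_2\ll\cE .
\]
For $u\in B^u$ and $|\theta|\le1$, Proposition~\ref{prop:R}(a) gives
\[
|\pi(u)f-f|_2^2\ll|f|_2^2-|Rf|_2^2,\qquad
|U^\theta f-f|_2^2\le|U^\theta f_j-f_j|_2^2\ll|f_j|_2^2-|f|_2^2 .
\]
Summing these and applying Lemma~\ref{lem:gap},
\[
\delta(b)^2|Rf|_2^2\le\delta(b)^2|f|_2^2\le C\big(|f_j|_2^2-|Rf|_2^2+\cE^2\big).
\]
Hence $|f_{j+1}|_2\le(1+\delta(b)^2/C)^{-1/2}|f_j|_2+O(\cE)$, and we iterate.
\end{proof}

The same argument gives the estimates that we need for the original flow. (Exponential rates are known in the examples, but are not required.) Choose a density on $G^s$ with the same properties as $\psi$. Let $\psi_K$ be the image of the corresponding measure under $n\mapsto n^{(-K)}$, and define
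\[
S_KW=\int W\circ n\;d\psi_K(n).
\]
Since $\psi_K$ is invariant under inversion, $S_K$ is self-adjoint.

\begin{cor}\label{cor:mix}
For $t,K\ge0$,
\begin{align}
\Big|\int V\;W\circ a_t\,d\mu-\int V\,d\mu\int W\,d\mu\Big|&\ll e^{-c\sqrt t}\,[V][W],\label{eq:mix}\\
\Big|S_KW-\int W\,d\mu\Big|_2&\ll e^{-c\sqrt K}\,[W].\label{eq:equi}
\end{align}
\end{cor}

\begin{proof}
Take $b=0$ and suppose that $\int W\,d\mu=0$. Repeat the proof of Lemma~\ref{lem:contract} with $U^L$ in place of $\bU$. All the functions involved have mean zero, so~\eqref{eq:sugap} replaces Lemma~\ref{lem:gap} and $\delta(b)$ becomes a constant. Choosing $k=\lfloor\sqrt t\rfloor$ and $L=t/k$ for $t\ge9$, we obtain
\[
|R(W\circ a_t)|_2\ll e^{-c\sqrt t}\,[W].
\]
Replacing $Y$ by $-Y$ gives~\eqref{eq:equi}. For~\eqref{eq:mix}, apply Proposition~\ref{prop:R}(c) at time $t/2$ with $f=W\circ a_{t/2}$.
\end{proof}

\section{Polynomial mixing}
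\label{sec:poly}

In this section we prove Theorems~\ref{thm:holder} and~\ref{thm:smooth}.

\subsection{Long excursions}

Fix a Lipschitz function $\Theta:[0,\infty)\to[0,1]$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. For $r>0$, set $\Theta_r=\Theta(\tau/r)$. By (H1),
\begin{equation}\label{eq:Theta}
|\Theta_r\circ g-\Theta_r|\ll|g|^\alpha1_{\{\tau>cr\}}\quad\text{for $|g|\le1$.}
\end{equation}
The following estimate is the source of the exponent $\beta-1$. It does not require $\tau$ to be bounded.

\begin{prop}\label{prop:exc}
Assume (H1) and~\eqref{eq:tail}. There is $\zeta\in(0,\frac12)$, depending only on $\beta$, such that
\[
\int\tau\,1_{\{\tau_t>r\}}\,d\mu\ll r^{1-\beta}\quad\text{for all $r\ge1$, $0\le t\le r^{2\zeta}$.}
\]
\end{prop}

\begin{proof}
By~\eqref{eq:tail} and~\eqref{eq:Theta}, $\int\Theta_y\,d\mu\ll y^{-\beta}$ and $[\Theta_y]\ll y^{-\beta/2}$. So by~\eqref{eq:mix}, for $y,z>0$ and $j\ge0$,
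\[
\mu(\tau>y,\ \tau\circ a_j>z)\ll(yz)^{-\beta}+e^{-c\sqrt j}(yz)^{-\beta/2}.
\]
Let $A\ge1$ and integrate over $y$. We use this bound for $z/A\le y\le Az$, the bound $C_2z^{-\beta}$ for smaller $y$, and the bound $C_2y^{-\beta}$ for larger $y$. This gives
\begin{equation}\label{eq:one}
\int\tau\,1_{\{\tau\circ a_j>z\}}\,d\mu\ll z^{1-\beta}\big\{A^{-1}+A^{1-\beta}+A^{1+\beta}(e^{-c\sqrt j}+z^{-\beta})\big\}.
\end{equation}

By (H1), $\tau_t\ll\sum_{0\le j\le t}\tau\circ a_j$. Thus $\tau_t>r$ implies that $\tau\circ a_j>z_j=cr(j+1)^{-2}$ for some integer $j\in[0,t]$. Apply~\eqref{eq:one} with $z=z_j$ and $A=(j+1)^q$, where $q=2\beta/\min\{1,\beta-1\}$. After summing over $j$, the terms containing $A^{-1}$, $A^{1-\beta}$ and $e^{-c\sqrt j}$ contribute $O(r^{1-\beta})$. The remaining term contributes $O(r^{1-2\beta}(t+1)^{q'})$, where $q'$ depends only on $\beta$. It suffices to take $2\zeta q'\le\beta$.
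\end{proof}

\subsection{Smoothing and truncation}

Fix a real even Schwartz function $\omega$ whose Fourier transform $\hat\omega(b)=\int\omega(s)e^{-ibs}ds$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write $\omega_h(s)=h^{-1}\omega(s/h)$. With $\xi$ as in Lemma~\ref{lem:gap} and $\zeta$ as in Proposition~\ref{prop:exc}, we use the scales
\begin{equation}\label{eq:scales}
\eps=\zeta/16,\qquad h=T^{-\eps/\xi},\qquad H=T^\eps,\qquad t_0=T^\zeta,\qquad N=T^{1/\zeta}.
\end{equation}
From now on, $T$ is large.

\begin{lemma}\label{lem:main}
Suppose that $\tau\le N$ satisfies the hypotheses of Theorem~\ref{thm:holder} or~\ref{thm:smooth}, and that $\|v\|_\eta,\|w\|_\eta\le1$. Then $\rho=\rho_{v,w}$ satisfies
\[
\text{(a)}\;\;|\rho*(\omega_h-\omega_H)(T)|\ll T^{1-\beta},\qquad
\text{(b)}\;\;|\rho*\omega_H(T)|\ll T^{1-\beta}.
\]
The implied constants depend on $\tau$ only through the constants in the hypotheses.
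\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:holder} and~\ref{thm:smooth}]
Normalise the observables to have norm at most one. Let $\tilde\tau$ be the truncation at level $N$, with flow $\tilde\phi$, invariant measure $\tilde\nu$ and correlation function $\tilde\rho$. By~\eqref{eq:tail}, $\nu$ and $\tilde\nu$ differ by $O(N^{1-\beta})$ in total variation.

We have $\phi_sx=\tilde\phi_sx$ for all $s\in[0,2T]$ unless $\tau(a_tx)>N/2$ for some $t\in[0,2T]$. In that case $\tau_{2T+1}(x)>cN$. Since $N^{2\zeta}=T^2$, Proposition~\ref{prop:exc} shows that this event has $\nu$-measure $O(N^{1-\beta})$. Hence $|\rho-\tilde\rho|\ll T^{1-\beta}$ on $[0,2T]$. Both functions are bounded and $\omega$ is Schwartz, so Lemma~\ref{lem:main} applied to $\tilde\tau$ gives
\[
|\rho*\omega_h(T)|\ll T^{1-\beta}.
\]

In Theorem~\ref{thm:holder}, $\rho$ has $m$ bounded derivatives. All moments of $\omega$ of positive order vanish, so $|\rho-\rho*\omega_h|\ll h^m$. Take $m\ge(\beta-1)\xi/\eps$.

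In Theorem~\ref{thm:smooth}, note that $\phi_sx=a_tx$ with $|t|\le|s|$. Hence $\rho$ is $\eta$-H\"older and $|\rho-\rho*\omega_h|\ll h^\eta$. Here Lemma~\ref{lem:gap} allows the choice $\xi=\eta\eps/(\beta-1)$.
\end{proof}

In proving Lemma~\ref{lem:main}, we subtract a constant from $w$ so that $\int w\,d\nu=0$, and then $\|w\|_\eta\le2$. Put $V=v\tau$ and $W=w\tau$. These functions are $O(N)$, with $\gamma$-H\"older constants $O(N)$.

\subsection{Frequencies away from zero}

\begin{proof}[Proof of Lemma~\ref{lem:main}(a)]
Let $\Omega=\omega_h-\omega_H$. Then $\int|\Omega|\ll1$ and $\int_{|s|\ge T/2}|\Omega|=\negl$. The substitution $s=\tau_t(x)$ gives
\[
\btau\,\rho*\Omega(T)=\int_XV(x)\int_\R W(a_tx)\,\Omega(\tau_t(x)-T)\,dt\,d\mu .
\]
Choose a smooth function $\chi:\R\to[0,1]$, supported in $[t_0,3T]$ and equal to $1$ on $[2t_0,2T]$, whose $j$th derivative is $O(t_0^{-j})$ for each $j$. If $t\notin[2t_0,2T]$, then $|\tau_t(x)-T|\ge T/2$ unless $\tau_{2t_0}(x)>T/2$. Returning to the variable $s$ and using Proposition~\ref{prop:exc}, we see that inserting $\chi(t)$ changes the integral by $O(T^{1-\beta})$. By Fourier inversion,
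\[
\btau\,\rho*\Omega(T)=\frac1{2\pi}\int\hat\Omega(b)e^{-ibT}\int\chi(t)c_b(t)\,dt\,db+O(T^{1-\beta}),
\qquad c_b(t)=\int V\,U^tW\,d\mu .
\]
The function $\hat\Omega$ is bounded and supported where $T^{-\eps}\le|b|\le2T^{\eps/\xi}$. It suffices to show that $\int\chi c_b\,dt=\negl$ uniformly for such $b$. Note that $\delta(b)^2\gg T^{-\zeta/8}$ in this range.

Take $k=L=\lceil T^{\zeta/4}\rceil$. By Lemma~\ref{lem:contract} and Proposition~\ref{prop:R}(c),
\begin{equation}\label{eq:avg}
\int V\,U^t\bU^kW\,d\mu=\negl\quad\text{uniformly for $t\ge t_0$.}
\end{equation}
We have $\bU^k=\int U^r\,d\vartheta(r)$ for a probability measure $\vartheta$ on $[0,2kL]$. Let $\cM$ denote convolution with $\vartheta$. For fixed $J\ge1$,
\[
\chi=\cM\chi_J+(I-\cM)^J\chi,\qquad\text{where }\;\chi_J=\sum_{j=0}^{J-1}(I-\cM)^j\chi .
\]
For large $T$, both $\chi_J$ and $(I-\cM)^J\chi$ are supported in $[t_0,4T]$, and $\chi_J=O(1)$. By~\eqref{eq:avg},
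\[
\int(\cM\chi_J)c_b\,dt=\int\chi_J(t)\int V\,U^t\bU^kW\,d\mu\,dt=\negl .
\]
Finally, $|(I-\cM)^J\chi|\ll(kL/t_0)^J\ll T^{-J\zeta/2}$ and $|c_b|\ll N^2$. Since $J$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Frequencies near zero}

For an integrable function $Z:X\times\R\to\R$, define
\begin{gather*}
Z^\flat(x)=\int_\R|Z(x,s)|\,ds,\qquad \|Z\|=\int Z^\flat\,d\mu,\qquad
M_r(Z)=\int_X\int_{-\infty}^r|Z|\,ds\,d\mu,\\
\cI(Z)=\int_X\int_\R Z(x,s)\,w(\phi_sx)\,ds\,d\mu .
\end{gather*}
Then $|\cI(Z)|\le2\|Z\|$, and
\[
\btau\,\rho*\omega_H(T)=\cI(Z_0),\qquad\text{where }\;Z_0(x,s)=V(x)\,\omega_H(s-T).
\]
The plan is to make $\|Z_0\|$ small by operations that hardly change $\cI(Z_0)$. All functions below depend on $T$.

\begin{defn}
We call $Z$ {\em tame} if each $Z(x,\cdot)$ has Fourier transform supported in $[-2/H,2/H]$, and there is a constant $q$ such that, with $Q=\exp((\log T)^q)$,
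\[
|Z(x,s)|+|\partial_sZ(x,s)|+|g|^{-\gamma}|Z(gx,s)-Z(x,s)|\le Q(1+|s|)^{-2}
\]
for all $x$, $s$ and $g\neq e$. For $A\ge0$, we say that $Z$ is {\em dominated by $A\tau$} if $\int(Z^\flat-A\tau)^+\,d\mu=\negl$.
\end{defn}

Given a tame $Z$, we may assume $q\ge1$, and we set $K=(\log T)^{2q+2}$. Then $Qe^{-c\sqrt K}=\negl$ for every $c>0$. By~\eqref{eq:equi},
\begin{equation}\label{eq:negl}
Q\,|S_K\tau-\btau|_2+\big|S_KZ^\flat-\|Z\|\big|_2+\int_\R\Big|S_KZ(\cdot,s)-\int Z(\cdot,s)\,d\mu\Big|_2\,ds=\negl .
\end{equation}
Such errors remain $\negl$ after multiplication by $\tau\le N$. For $n\in G^s$, define
\[
\cT_nZ(x,s)=Z(nx,s-\sigma_n(x)),
\]
and set
\[
PZ(x,s)=\frac{\tau(x)}{\btau}\int\cT_nZ(x,s)\,d\psi_K(n),\qquad
\Pi Z(x,s)=\frac{\tau(x)}{\btau}\int Z(\cdot,s)\,d\mu .
\]
Since $\nu$ is $\phi$-invariant and $\int w\,d\nu=0$, we have $\cI(\Pi Z)=0$. Also $M_r(\Pi Z)\le M_r(Z)$.

\begin{prop}\label{prop:shift}
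The measure $d\varpi=\tau(x)\tau(nx)\,d\psi_K(n)\,d\mu(x)$ has bounded total mass, and
\[
\varpi\{(n,x):|\sigma_n(x)|>r\}\ll r^{1-\beta}\quad\text{for $H^{1/2}\le r\le T$.}
\]
\end{prop}

\begin{proof}
Under $\varpi$, both $x$ and $nx$ have density $\tau S_K\tau$. By~\eqref{eq:negl}, this equals $\btau\tau$ up to an error $\negl$ in $L^1$. For $n\in\supp\psi_K$, we have $|n^{(2K)}|\ll e^{-\lambda K}$. So by~\eqref{eq:equiv} and Proposition~\ref{prop:hol},
\[
\sigma_n(x)=\tau_{2K}(x)-\tau_{2K}(nx)+O(Ne^{-\gamma\lambda K}).
\]
Hence $|\sigma_n(x)|>r$ forces $\tau_{2K}(x)>r/2$ or $\tau_{2K}(nx)>r/2$. As $2K\le(r/2)^{2\zeta}$ for large $T$, Proposition~\ref{prop:exc} applies.
\end{proof}

\begin{prop}\label{prop:P}
Let $Z$ be tame and dominated by $A\tau$, where $A=O(1)$. Set $c_0=\frac12\eps\min\{1,\beta-1\}$ and fix $c_1\in(0,1)$. Then
\begin{itemize}
\item[(a)] $PZ$ and $\Pi Z$ are tame and dominated by $\|Z\|\tau$.
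\item[(b)] $\|PZ-\Pi Z\|\le CAT^{-c_0}+\negl$.
\item[(c)] $M_{r-c_1T}(PZ)\le M_r(Z)+O(T^{1-\beta})$ for all $r$.
\item[(d)] $|\cI(PZ)-\cI(Z)|\ll M_{T/2}(Z)+M_{T/2}(PZ)+T^{1-\beta}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $n\in\supp\psi_K$. Then $n^{(K)}$ is bounded, so $\|\Ad n\|\ll e^{2\Lambda K}$. By~\eqref{eq:equiv} with $t=K$ and Proposition~\ref{prop:hol}, both the supremum and the $\gamma$-H\"older constant of $\sigma_n$ are $O(Ne^{CK})$. It follows that $\cT_nZ$ is tame, with a larger $q$ independent of $n$. Averaging and multiplication by $\tau$ preserve tameness. Finally, $(\Pi Z)^\flat\le\|Z\|\tau$ and $(PZ)^\flat\le\tau S_KZ^\flat$, and we apply~\eqref{eq:negl}.

(b) If the shift $\sigma_n(x)$ is omitted from the definition of $PZ$, then the result differs from $\Pi Z$ by $\negl$ in norm, by~\eqref{eq:negl}. To estimate the effect of the shift, note that $Z(y,\cdot)=Z(y,\cdot)*\omega_{H/2}$. Therefore
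\[
\int_\R|Z(y,s-\sigma)-Z(y,s)|\,ds\ll\min\{1,|\sigma|/H\}\,Z^\flat(y).
\]
Using domination,
\[
\|PZ-\Pi Z\|\le CA\int\min\{1,|\sigma_n(x)|/H\}\,d\varpi+\negl .
\]
By Proposition~\ref{prop:shift} with $r=H^{1/2}$, the integral is $O(H^{-1/2}+H^{-(\beta-1)/2})$.

(c) Let $f(y)=\int_{-\infty}^r|Z(y,s)|\,ds$, so $f\le2Q$. The pairs $(n,x)$ with $|\sigma_n(x)|\le c_1T$ contribute at most
\[
\btau^{-1}\int f\,S_K\tau\,d\mu=M_r(Z)+\negl
\]
to $M_{r-c_1T}(PZ)$. The other pairs contribute $O(T^{1-\beta})$, by domination and Proposition~\ref{prop:shift}.

(d) Let $\cI^+(Z)$ be the part of the integral $\cI(Z)$ where $s\ge\tau_{t_0}(x)$, that is,
\[
\cI^+(Z)=\int_X\int_{t_0}^\infty Z(x,\tau_t(x))\,W(a_tx)\,dt\,d\mu .
\]
In the omitted region, either $s<T/2$ or $\tau_{t_0}(x)>T/2$. By domination and Proposition~\ref{prop:exc},
\[
|\cI(Z)-\cI^+(Z)|\ll M_{T/2}(Z)+T^{1-\beta},
\]
and likewise for $PZ$. So it suffices to prove that $\cI^+(PZ)=\cI^+(Z)+\negl$.

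Let $n\in\supp\psi_K$, and suppose that $Z'$ is integrable with $|Z'|+|\partial_sZ'|\le NQ$. By~\eqref{eq:equiv} and invariance of $\mu$ respectively,
\begin{align*}
\cI^+(\cT_nZ')&=\int_X\int_{t_0}^\infty Z'\big(nx,\tau_t(nx)-\sigma_{n^{(t)}}(a_tx)\big)\,W(a_tx)\,dt\,d\mu,\\
\cI^+(Z')&=\int_X\int_{t_0}^\infty Z'\big(nx,\tau_t(nx)\big)\,W(n^{(t)}a_tx)\,dt\,d\mu .
\end{align*}
Since $|n^{(t)}|\ll e^{-\lambda(t-K)}$, the integrands differ by $O(N^3Qe^{-\gamma\lambda(t-K)})$. As $t_0=T^\zeta$, the integrals differ by $\negl$.

Take $Z'=\btau^{-1}(\tau\circ n^{-1})Z$, so that $\cT_nZ'=\btau^{-1}\tau\,\cT_nZ$. Averaging over $n$ and using~\eqref{eq:negl},
\[
\cI^+(PZ)=\cI^+\big(\btau^{-1}(S_K\tau)Z\big)+\negl=\cI^+(Z)+\negl. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}(b)]
Fix an integer $J\ge\beta/c_0$ and let $c_1=1/(8J)$. The function $Z_0$ is tame and dominated by $C\tau$, and $M_{3T/4}(Z_0)=\negl$. For $0\le j<J$, define
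\[
Z_j'=PZ_j,\qquad Z_{j+1}=PZ_j'-\Pi Z_j' .
\]
Each application of $P$ uses the value of $K$ belonging to its argument. The number of steps does not depend on $T$, so by Proposition~\ref{prop:P}(a), all of these functions are tame and dominated by $C\tau$.

The operator $P$ is applied $2J$ times, and $3T/4-2Jc_1T=T/2$. Hence by part~(c), $M_{T/2}=O(T^{1-\beta})$ for all of these functions. By part~(d) and the identity $\cI(\Pi Z_j')=0$,
\[
\cI(Z_0)=\cI(Z_J)+O(T^{1-\beta}).
\]
By part~(a), $Z_j'$ is dominated by $\|Z_j\|\tau$. So part~(b) gives
\[
\|Z_{j+1}\|\le CT^{-c_0}\|Z_j\|+\negl .
\]
Therefore $|\cI(Z_J)|\le2\|Z_J\|\ll T^{-\beta}$, and the lemma follows.
\end{proof}

\part{Applications and optimality}

\section{Teichm\"uller flows and homogeneous flows}

We verify the hypotheses of Part~I for two families of examples in Subsections~\ref{sec:teich} and~\ref{sec:hom}. The lower bound used in both is proved in Subsection~\ref{sec:lower}.

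\subsection{Teichm\"uller flows}
\label{sec:teich}

Let $X$ be a stratum of translation surfaces of unit area, with its action of $G=\SL_2(\R)$. The Teichm\"uller flow is $a_t=\operatorname{diag}(e^t,e^{-t})$, and~\eqref{eq:gen} clearly holds. Let $\mu$ be any ergodic $G$-invariant probability measure. Eskin \& Mirzakhani~\cite{EMi} proved that $\mu$ is affine, and Avila \& Gou\"ezel~\cite{AG} proved that every affine measure has a spectral gap. (For Masur--Veech measures, the gap is due to~\cite{AGY}.)

Let $\sys(x)$ be the length of a shortest saddle connection. Then $\sys(gx)\le\|g\|\sys(x)$ for $g\in G$, and
\begin{equation}\label{eq:sys}
y^2\ll\mu(\sys<y)\ll y^2\quad\text{for small $y>0$.}
\end{equation}
The upper bound follows from the Siegel--Veech formula~\cite{V,EMa}. For the lower bound, choose $\ell$ with $\mu(\sys<\ell)>0$. If $\sys(x)<\ell$, then a set of rotations $k$ of measure $\gg e^{-2t}$ brings a shortest saddle connection within angle $e^{-2t}$ of the vertical. For these, $\sys(a_tkx)<2\ell e^{-t}$. Now use invariance of $\mu$.

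Given $\beta>1$ and a smooth compactly supported probability density $\psi_G$ on $G$, define
\begin{equation}\label{eq:cusp}
\tau(x)=\int_G\max\{1,\sys(gx)^{-2/\beta}\}\,\psi_G(g)\,dg .
\end{equation}

\begin{thm}\label{thm:teich}
Let $\mu$ be an ergodic $\SL_2(\R)$-invariant probability measure on a stratum.
\begin{itemize}
\item[(a)] Every time change of the Teichm\"uller flow with $\tau\in C^\alpha$ and $\inf\tau>0$ is rapid mixing.
\item[(b)] If moreover $\tau$ is $C^2$ along $G$-orbits with bounded derivatives, then $\rho_{v,w}(T)=\negl$ for all $v,w\in C^\eta$.
\item[(c)] For the time change~\eqref{eq:cusp}, there is $C\ge1$ such that for all large $T$,
\[
C^{-1}T^{-(\beta-1)}\le\sup_{\|v\|_\eta,\|w\|_\eta\le1}|\rho_{v,w}(T)|\le CT^{-(\beta-1)} .
\]
\end{itemize}
\end{thm}

\begin{proof}
Parts (a) and (b) follow from Corollary~\ref{cor:rapid} and Theorem~\ref{thm:smooth}. In (c), $\tau$ is comparable to $\max\{1,\sys^{-2/\beta}\}$, and moving derivatives onto $\psi_G$ gives (H3). By~\eqref{eq:sys}, $\mu(\tau>r)$ is comparable to $r^{-\beta}$ for large $r$. Apply Theorem~\ref{thm:smooth} and Proposition~\ref{prop:lower}.
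\end{proof}

\subsection{Homogeneous flows}
\label{sec:hom}

Let $X=G/\Gamma$, where $\Gamma$ is a lattice in a connected Lie group $G$, and let $\mu$ be Haar probability measure. By Bekka \& Cornulier~\cite{BC}, the mean zero functions in $L^2(\mu)$ contain no almost $G$-invariant vectors. This is~\eqref{eq:gap}. Hence Theorem~\ref{thm:holder} and Corollary~\ref{cor:rapid} apply to every flow on $X$ satisfying~\eqref{eq:gen}. The lattice need not be cocompact or irreducible.

The subalgebra generated by $\fg^s$ and $\fg^u$ is normalised by $\fg^c$, so it is an ideal. Thus for semisimple $G$, condition~\eqref{eq:gen} says that $\ad Y$ has an eigenvalue with nonzero real part on each simple factor.

For example, let $X=\SL_k(\R)/\SL_k(\Z)$, $k\ge2$, with any nontrivial diagonal flow. Let $\sys(x)$ now denote the length of a shortest nonzero lattice vector. Then $\mu(\sys<y)$ is comparable to $y^k$ for small $y$; see~\cite[Section~7]{KM99}. So Theorem~\ref{thm:teich} holds with the same proof, with the exponent $2/\beta$ in~\eqref{eq:cusp} replaced by $k/\beta$.

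\subsection{Lower bounds}
\label{sec:lower}

We return to the general setting of Section~\ref{sec:setup}.

\begin{prop}\label{prop:lower}
Let $\tau$ be integrable and satisfy (H1). There are $w\in\bigcap_mC^{\eta,m}$ and $c,C>0$ such that
\[
\sup_{\|v\|_\eta\le1}|\rho_{v,w}(T)|\ge cT\,\mu(\tau>CT)\quad\text{for all $T\ge1$.}
\]
In particular, the conclusion of either Theorem~\ref{thm:holder} or Theorem~\ref{thm:smooth} implies~\eqref{eq:tail}.
\end{prop}

\begin{proof}
Fix $r_0$ with $\int\Theta_{r_0}\,d\nu\le\frac12$. Let $w$ be obtained from $w_0=\Theta_{r_0}$ as in Remark~\ref{rmk:moll}. Then $\int w\,d\nu\le\frac12$, and by (H1) there is $r_1$ such that $w=1$ on $\{\tau\ge r_1\}$.

Let $v=\Theta_{CT}$. By~\eqref{eq:Theta}, $\|v\|_\eta$ is bounded independently of $T$. If $C$ is large and $v(x)\neq0$, then (H1) gives $\tau(a_tx)\ge\max\{T,r_1\}$ for all $t\in[0,1]$. Hence $\phi_Tx=a_tx$ for some $t\in[0,1]$, and $w(\phi_Tx)=1$. Consequently,
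\[
\rho_{v,w}(T)=\Big(1-\int w\,d\nu\Big)\int v\,d\nu\ge\frac12\nu(\tau>CT)\ge\frac{CT}{2\btau}\,\mu(\tau>CT). \qedhere
\]
\end{proof}

\end{document}
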